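\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\allowdisplaybreaks
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CP}{C_{\mathrm{Perf}}}

\begin{document}

\title{Perfect Secrecy at a Positive Rate for Wiretap Channels of Type II with Any Tapped Fraction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The capacity of the wiretap channel of type II (WTC II) is known when the leakage only has to be negligible. Much less is known when it must be exactly zero. Over a binary alphabet, zero-leakage codes that never err, linear codes among them, have rate zero as soon as the eavesdropper taps half of the symbols. We show that this barrier disappears once an exponentially small error probability is tolerated: the perfect-secrecy capacity is positive for every tapped fraction $\alpha<1$. For a noiseless binary main channel and $\alpha\ge\frac12$, it lies between $(1-\alpha)^{O(\log^*\frac{1}{1-\alpha})}$ and $(1-\alpha)^2$, so its decay is determined up to an iterated-logarithm factor in the exponent. The lower bound withstands a small amount of noise. It follows that a discrete memoryless main channel supports perfect secrecy at a positive rate for all $\alpha<1$ if and only if its zero-error capacity is positive.

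The codes come from a parity-splitting lemma. It states that parity is the product of two Boolean functions, each close in $L^1$ to a polynomial whose degree is an arbitrarily small fraction of the dimension. The corresponding statement in $L^2$ is false. The same codes give constant-rate secret sharing with one-bit shares and perfect privacy against any fixed fraction of the parties. They are also perfectly secure against $\alpha n/2$ quantum queries to a codeword of length $n$.
\end{abstract}

\section{Introduction}\label{SEC:intro}

Secrecy criteria for wiretap channels have been tightened several times, from weak secrecy to strong secrecy and then to semantic security (SS). Each of them lets the eavesdropper learn a little. Shannon's original criterion, perfect secrecy \cite{Shannon}, asks that the eavesdropper's observation be independent of the message. Unlike the others, it involves no security parameter and does not degrade however many times a code is used. This paper asks at what rates it can be met when the eavesdropper chooses which symbols to read.

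That model is the wiretap channel of type II (WTC II) of Ozarow and Wyner \cite{OW}, an adversarial counterpart of Wyner's wiretap channel \cite{Wyner}. The eavesdropper sees any $\alpha n$ of the $n$ transmitted symbols. With a noiseless binary main channel the secrecy capacity is $1-\alpha$. Nafea and Yener \cite{NY} gave bounds for noisy main channels. Goldfeld, Cuff and Permuter \cite{GCP} then found the capacity for every discrete memoryless channel (DMC), and showed through a stronger soft-covering lemma that it is attained with SS. Their leakage is exponentially small, but it is not guaranteed to be zero.

The standard way to obtain zero leakage is coset coding \cite{OW,Wei}, which requires a linear code of minimum distance larger than $\alpha n$. The Gilbert--Varshamov bound gives the rate $1-h(\alpha)$ for $\alpha<\frac12$, and the Plotkin bound leaves no positive rate for $\alpha\ge\frac12$. Nonlinearity alone does not help. Following Chor \emph{et al.} \cite{Chor}, Friedman \cite{Friedman} proved a Plotkin-type bound for resilient functions. Dodis, Sahai and Smith \cite{DSS} extended it to perfect all-or-nothing transforms, which are zero-leakage, zero-error codes with arbitrary stochastic encoders. Constant-rate binary schemes for $\alpha\geq\frac12$ have accordingly given up perfect secrecy \cite{DSS,CDS,Lin}.

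One may instead keep the secrecy perfect and allow a vanishing error probability, as is usual in channel coding. Bogdanov, Ishai, Viola and Williamson \cite{BIVW} related this setting, for one-bit secrets, to approximation by polynomials. Cheng, Ishai and Li \cite{CIL} used the relaxation to share long secrets with circuits of constant depth. To our knowledge, no positive rate was known in this setting for binary symbols and any $\alpha\ge\frac12$.

We prove that the rate is positive for every $\alpha<1$. Thus the critical tapped fraction for perfect secrecy is $1$, as it is for SS, rather than $\frac12$. The achieved rate is $(1-\alpha)^{O(\log^*\frac{1}{1-\alpha})}$, while no code exceeds $(1-\alpha)^2$. For a general DMC, the distance of the critical fraction from $1$ is governed, with the same precision, by the smallest overlap between two rows of the transition matrix.

The reason is a difference between two norms. The bound of \cite{DSS} is an $L^2$ argument, whereas error probabilities are measured in $L^1$. We construct Boolean functions $\sigma$ and $\tau$ whose product is parity and which are both close in $L^1$ to polynomials of low degree. Multiplying a low-degree polynomial by parity produces a function that is invisible in all but the largest marginals. Hence $\sigma$, $\tau$ and $\sigma\tau$ can all be hidden at once, after a modification of small total mass. The starting point is a polynomial that equals the indicator of a Hamming sphere up to two remainders, one small in $L^1$ and one small in $L^2$. Both are negligible in a sum over random centers. A recursion then brings the dimension down to nearly a polynomial in $\frac1{1-\alpha}$.

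Several ingredients are classical: Bernstein's weighted approximation problem, hypercontractivity \cite{ODonnell}, block composition of polynomials \cite{NS}, and nested linear codes \cite{CCGHV}. The upper bound adapts the kernel behind Rao's bound \cite{Rao} and van Dam's oracle interrogation \cite{vanDam}. A related failure of $L^2$ spectral estimates below the exponent $2$ appears in the recent counterexample to heat smoothing by Heilman and Ivanisvili \cite{HI}. That construction leaves the dimension uncontrolled and is not used here, where the ratio of degree to dimension is the quantity of interest.

Section \ref{SEC:prelim} fixes notation. The parity-splitting lemma is stated and proved in Section \ref{SEC:split}. As a first application, Section \ref{SEC:symbol} hides a single symbol from a large alphabet. Section \ref{SEC:wtc} contains the WTC II theorems and their proofs, and Section \ref{SEC:summary} discusses what remains open.

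\section{Notations and Preliminaries}\label{SEC:prelim}

We write $[1:n]=\{1,\dots,n\}$. Rates and the binary entropy function $h$ are in bits. For $z>1$, $\log^*z$ is the least $j\ge1$ for which the $j$-fold iterated natural logarithm of $z$ is at most $1$. Constants implied by $O(\cdot)$ are absolute.

The cube $\Omega_n=\{-1,1\}^n$ carries the uniform probability measure, and $\|F\|_p=(\E|F|^p)^{1/p}$. The coordinatewise product of $\mathbf c,\mathbf x\in\Omega_n$ is $\mathbf{cx}$. Every $F:\Omega_n\to\mathbb R$ is a unique linear combination of the orthonormal monomials $\chi_{\mathcal S}(\mathbf x)=\prod_{i\in\mathcal S}x_i$, and $\deg F$ is the largest $|\mathcal S|$ that occurs. The \emph{parity} function is $\chi=\chi_{[1:n]}$, the dimension being clear from the context. Degrees are subadditive under products and unchanged by the shift $F(\mathbf x)\mapsto F(\mathbf{cx})$.

Three facts are used throughout. First, by orthogonality,
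\begin{equation}
\E[\chi F]=0\quad\text{whenever }\deg F<n.\label{EQ:orth}
\end{equation}
Second, if $\deg F\le d$, then Bonami's inequality \cite[Chapter 9]{ODonnell} states that $\|F\|_4\le3^{d/2}\|F\|_2$. Together with H\"older's inequality $\|F\|_2\le\|F\|_1^{1/3}\|F\|_4^{2/3}$, it gives
\begin{equation}
\|F\|_2\le3^d\|F\|_1.\label{EQ:hyper}
\end{equation}
Third, let $(F_i,G_i)$, $i\in[1:r]$, be independent pairs of random variables with $\E|F_i|\le1$ and $\E|F_i-G_i|\le\xi\le1/r$. Expanding the product of the terms $F_i+(G_i-F_i)$ shows that
\begin{equation}
\E\Big|\prod_{i=1}^rF_i-\prod_{i=1}^rG_i\Big|\le(1+\xi)^r-1\le2r\xi.\label{EQ:prod}
\end{equation}

\section{The Parity-Splitting Lemma}\label{SEC:split}

\begin{definition}[Splitting]
An $(n,\delta,\epsilon)$-splitting is a pair of functions $\sigma,\tau:\Omega_n\to\{-1,1\}$ with $\sigma\tau=\chi$, for which there are real polynomials $g_\sigma,g_\tau$ of degree at most $\delta n$ such that $\|\sigma-g_\sigma\|_1\le\epsilon$ and $\|\tau-g_\tau\|_1\le\epsilon$.
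\end{definition}

\begin{lemma}[Parity-Splitting Lemma]\label{LEM:split}
For every $\delta\in(0,\frac12]$ there is an $(n,\delta,\delta)$-splitting with
\begin{equation}
n\le\delta^{-O(\log^*(1/\delta))}.
\end{equation}
\end{lemma}

\begin{remark}
Multiplication by $\chi$ sends $\chi_{\mathcal S}$ to $\chi_{\mathcal S^c}$. Therefore one of $\sigma$ and $\tau$ has at least half of its squared $L^2$ norm in degrees $n/2$ and above, and the lemma has no $L^2$ analogue. The approximating polynomials take very large values on rare sets.
\end{remark}

The proof has four steps. Lemmas \ref{LEM:sphere} and \ref{LEM:exist} show that splittings exist, with no bound on $n$. Lemma \ref{LEM:amp} lowers the error and Lemma \ref{LEM:comp} lowers the relative degree, each at a controlled cost in dimension.

\begin{lemma}[Sphere Polynomial]\label{LEM:sphere}
For all $\delta,\eta\in(0,1)$ there are $n$, a set $\mathcal A\subset\Omega_n$ of measure $p\in(0,\eta]$ on which $\chi=1$, and a polynomial $g$ of degree at most $\delta n$, such that
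\begin{equation}
g=\one_{\mathcal A}+a+b,\qquad\|a\|_1\le\eta p,\qquad\|b\|_2^2\le\eta p.\label{EQ:sphere}
\end{equation}
\end{lemma}

\begin{IEEEproof}
Choose a rational $q\in(\frac12,1)$ with $\lambda\triangleq\ln\frac{q}{1-q}\le\delta$, and put $\epsilon=0.15\lambda\eta$. By Appendix \ref{APP:H}, there is a real univariate polynomial $H$ with
\begin{equation}
H(0)=1,\qquad|H(j)|\le\epsilon e^{0.1\lambda|j|}\quad\text{for all integers }j\ne0.\label{EQ:H}
\end{equation}
This polynomial is fixed before $n$ is chosen.

Take $n$ large and such that $w_0=qn$ is an even integer. Let $w=w(\mathbf x)$ be the number of coordinates of $\mathbf x$ equal to $-1$, which is a polynomial of degree one. Set
\begin{equation}
\mathcal A=\{w=w_0\},\qquad D=\lfloor0.75\lambda w_0\rfloor,\qquad g=\Big(\frac w{w_0}\Big)^DH(w-w_0).
\end{equation}
Then $\chi=g=1$ on $\mathcal A$. For large $n$ we have $p\le\eta$, $\deg g\le D+\deg H\le\delta n$, and $0.7\lambda\le D/w_0\le0.75\lambda$.

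Let $p_w=2^{-n}\binom nw$ and $j=w-w_0$. The sequence $p_we^{\lambda w}$ is proportional to the binomial distribution with parameters $n$ and $q$, which is largest at $w_0$. Hence $p_w\le pe^{-\lambda j}$. Also $0\le(w/w_0)^D\le e^{Dj/w_0}$. Combining these bounds with \eqref{EQ:H}, the value of $g$ at weight $w$ satisfies
\begin{subequations}
\begin{align}
|g|\,p_w&\le p\epsilon\,e^{(0.75+0.1-1)\lambda j}=p\epsilon\,e^{-0.15\lambda j},&&j>0,\\
g^2p_w&\le p\epsilon^2e^{(-1.4+0.2+1)\lambda|j|}=p\epsilon^2e^{-0.2\lambda|j|},&&j<0.
\end{align}
\end{subequations}
Let $a=g\one_{\{w>w_0\}}$ and $b=g\one_{\{w<w_0\}}$. Summing over $j$ gives $\|a\|_1\le p\epsilon/(0.15\lambda)=\eta p$ and $\|b\|_2^2\le p\epsilon^2/(0.2\lambda)\le\eta p$.
\end{IEEEproof}

The remainder $b$ may be much larger than $\one_{\mathcal A}$ in $L^1$. However, in a sum of about $1/p$ random shifts of $g$, the centered copies of $b$ nearly cancel. The next proof exploits this.

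\begin{lemma}[Existence]\label{LEM:exist}
For every $\delta\in(0,1)$ there is an $(n,\delta,\delta)$-splitting for some $n$.
\end{lemma}

\begin{IEEEproof}
Fix an integer $L\ge16$, and then $\eta\in(0,L^{-3/4}]$, such that
\begin{equation}
\big(e^{16/\sqrt L}-1\big)+e^{-2L^{1/4}}\le\frac\delta4,\qquad 3^L\cdot6L\sqrt\eta\le\frac\delta4.\label{EQ:Leta}
\end{equation}
Apply Lemma \ref{LEM:sphere} with parameters $\delta/L$ and $\eta$. Since $p\le L^{-3/4}$, there is an integer $M$ with $\theta\triangleq Mp\in[L^{-3/4},2L^{-3/4}]$. In particular, $\theta\le\frac14$.

Draw independent uniform centers $\mathbf C_{i,j}\in\Omega_n$, for $i\in[1:L]$ and $j\in[1:M]$, and define
\begin{equation}
Z_i(\mathbf x)=\sum_{j=1}^M\one_{\mathcal A}(\mathbf C_{i,j}\mathbf x),\qquad W=\prod_{i=1}^L(1-2Z_i),\qquad\sigma=\operatorname{sign}W,\qquad\tau=\chi\sigma.
\end{equation}
The integer $W$ is odd, so $\sigma$ is well defined. Fix $\mathbf x$ and take expectations over the centers. The points $\mathbf C_{i,j}\mathbf x$ are independent and uniform, so the $Z_i$ are independent binomial variables of mean $\theta$.

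\textbf{Multilinear expansion:} We have $\E(1-2Z_i)^2=1+4\E[Z_i(Z_i-1)]\le1+4\theta^2$. As $|W|\ge1$,
\begin{equation}
\E|W-\sigma|=\E|W|-1\le\E W^2-1\le e^{16/\sqrt L}-1.\label{EQ:Wsigma}
\end{equation}
Writing $U_i=Z_i-\theta$, so that $\E|U_i|\le2\theta\le1$, we obtain
\begin{equation}
W=(1-2\theta)^L+\sum_{\emptyset\ne\mathcal T\subseteq[1:L]}\beta_{\mathcal T}\prod_{i\in\mathcal T}U_i,\qquad\beta_{\mathcal T}=(-2)^{|\mathcal T|}(1-2\theta)^{L-|\mathcal T|}.\label{EQ:Wexp}
\end{equation}
Here $0\le(1-2\theta)^L\le e^{-2L^{1/4}}$ and $\sum_{\mathcal T}|\beta_{\mathcal T}|\le3^L$.

\textbf{Approximating $U_i$ and $\chi U_i$:} Consider the following polynomials of degree at most $\delta n/L$:
\begin{equation}
V_i(\mathbf x)=\sum_{j=1}^M\big(g(\mathbf C_{i,j}\mathbf x)-\E g\big),\qquad V_i'(\mathbf x)=\sum_{j=1}^M\chi(\mathbf C_{i,j})\,g(\mathbf C_{i,j}\mathbf x).
\end{equation}
By \eqref{EQ:sphere}, $V_i-U_i$ is a sum of $M$ independent centered copies of $a+b$. Next, $\chi(\mathbf x)V_i'(\mathbf x)=\sum_j(\chi g)(\mathbf C_{i,j}\mathbf x)$. Since $\chi=1$ on $\mathcal A$, we have $\chi g=\one_{\mathcal A}+\chi a+\chi b$, and this function has mean zero by \eqref{EQ:orth}. Thus $\chi V_i'-U_i$ is a sum of $M$ independent centered copies of $\chi a+\chi b$. In both sums, bound the $a$-part by the triangle inequality and the $b$-part by its standard deviation. This gives
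\begin{equation}
\max\big\{\E|V_i-U_i|,\ \E|\chi V_i'-U_i|\big\}\le2M\|a\|_1+\sqrt M\,\|b\|_2\le2\theta\eta+\sqrt{\theta\eta}\le3\sqrt\eta.\label{EQ:UV}
\end{equation}

\textbf{The approximants:} Let
\begin{equation}
g_\sigma=\sum_{\mathcal T\ne\emptyset}\beta_{\mathcal T}\prod_{i\in\mathcal T}V_i,\qquad g_\tau=\sum_{\mathcal T\ne\emptyset}\beta_{\mathcal T}\,V'_{\min\mathcal T}\prod_{i\in\mathcal T\setminus\{\min\mathcal T\}}V_i.
\end{equation}
Both have degree at most $\delta n$. Different indices $i$ use independent centers, so \eqref{EQ:prod} applies to each term, with $\xi=3\sqrt\eta$. By \eqref{EQ:Leta} and \eqref{EQ:Wsigma}--\eqref{EQ:UV}, each of $\E|\sigma-g_\sigma|$ and $\E|\tau-g_\tau|=\E|\sigma-\chi g_\tau|$ is at most $\delta/2$. Averaging over $\mathbf x$, we find a choice of centers with $\|\sigma-g_\sigma\|_1+\|\tau-g_\tau\|_1\le\delta$.
\end{IEEEproof}

\begin{lemma}[Amplification]\label{LEM:amp}
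If an $(n,\delta,\delta)$-splitting exists, then a $(kn,6\delta,e^{-\delta k})$-splitting exists for every integer $k\ge1$.
\end{lemma}

\begin{IEEEproof}
Take $\prod_{i=1}^k\sigma(\mathbf x_i)$ and $\prod_{i=1}^k\tau(\mathbf x_i)$ on $k$ disjoint blocks. Their product is the parity of all $kn$ coordinates. Write $\sigma=g_\sigma+\Delta$, expand the first product, and keep the terms with at most $5\delta k$ factors $\Delta$. Each such factor has degree at most $n$, so the retained terms have degree at most $5\delta kn+k\delta n$. The discarded terms have total $L^1$ norm at most
\begin{equation}
\sum_{j>5\delta k}\binom kj\delta^j(1+\delta)^{k-j}\le e^{-5\delta k}(1+\delta+e\delta)^k\le e^{-\delta k}.
\end{equation}
The second product is treated in the same way.
\end{IEEEproof}

To lower the relative degree, we feed the two outputs of one splitting into a pair of inputs of another. A monomial that uses only one member of the pair is then cheap to approximate. A monomial that uses both is expensive, but a random pairing makes such coincidences rare.

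\begin{lemma}[Composition]\label{LEM:comp}
Let $G\ge3$. Suppose that there are
\begin{enumerate}
\item an $(n,\delta,\epsilon)$-splitting with $n$ even, $0<\delta\le e^{-22G}$ and $\epsilon\le1$;
\item an $(N,\frac1{8G},\epsilon')$-splitting with $N\ge8G$ and $n\epsilon'\le1$.
\end{enumerate}
Then there is an $\big(\frac{n(N+2)}2,\ \frac\delta G,\ \epsilon+3e^{-\delta n}+10n\epsilon'\big)$-splitting.
\end{lemma}

\begin{IEEEproof}
Denote the two splittings by $(\sigma,\tau)$ and $(\sigma_0,\tau_0)$. Put $d=\delta n$ and $m=\lceil d/(4G)\rceil$.

\textbf{Pairing:} Divide $[1:n]$ into $n/2$ pairs uniformly at random. For a fixed $\mathcal S$ with $|\mathcal S|\le d$,
\begin{equation}
\mathbb P\big(\mathcal S\text{ contains at least }m\text{ pairs}\big)\stackrel{(a)}\le\binom{n/2}m\delta^{2m}\stackrel{(b)}\le(2eG\delta)^m\stackrel{(c)}\le e^{-5d}.
\end{equation}
For (a), one may equivalently fix the pairs and draw $\mathcal S$ uniformly among the sets of its size. Any $2m$ given elements then lie in $\mathcal S$ with probability at most $\delta^{2m}$. Step (b) uses $\binom{n/2}m\le(\frac{en}{2m})^m$ and $m\ge\frac{\delta n}{4G}$. Step (c) holds because $2eG\delta\le e^{-20G}$.

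Delete from $g_\sigma$ and $g_\tau$ every monomial that contains at least $m$ pairs, and call the results $\tilde g_\sigma$ and $\tilde g_\tau$. Since $\|g_\sigma\|_1,\|g_\tau\|_1\le2$, Parseval's identity and \eqref{EQ:hyper} give
\begin{equation}
\E\big[\|g_\sigma-\tilde g_\sigma\|_2^2+\|g_\tau-\tilde g_\tau\|_2^2\big]\le8\cdot9^de^{-5d}\le8e^{-2d}.
\end{equation}
Fix a pairing for which this bound holds without the expectation. Then
\begin{equation}
\|\sigma-\tilde g_\sigma\|_1\le\epsilon+3e^{-d},\qquad\|\tilde g_\sigma\|_1\le5,\label{EQ:trunc}
\end{equation}
and the same is true for $\tau$.

\textbf{Substitution:} Map a block $(\mathbf x,x',x'')\in\Omega_{N+2}$ to
\begin{equation}
(u,v)=\big(\sigma_0(\mathbf x)x',\ \tau_0(\mathbf x)x''\big).\label{EQ:uv}
\end{equation}
The image is uniform on $\Omega_2$, and $uv$ is the parity of the block. Using one block for each pair defines a measure-preserving map $\pi:\Omega_{n(N+2)/2}\to\Omega_n$ with $\chi\circ\pi=\chi$. The new splitting is $(\sigma\circ\pi,\tau\circ\pi)$. We construct the approximant of $\sigma\circ\pi$; that of $\tau\circ\pi$ is obtained identically.

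Let $J:L^1(\Omega_2)\to L^1(\Omega_{N+2})$ be the isometry given by the substitution \eqref{EQ:uv}. Let $\Phi$ be the linear map that agrees with $J$ on $1$ and $uv$, and sends $u$ to $g_{\sigma_0}(\mathbf x)x'$ and $v$ to $g_{\tau_0}(\mathbf x)x''$. Each coefficient of a function on $\Omega_2$ is bounded by its $L^1$ norm, so $\|\Phi-J\|\le2\epsilon'$. By Fubini's theorem, the norm of a tensor product of operators between $L^1$ spaces is at most the product of their norms. Therefore
\begin{equation}
\big\|\Phi^{\otimes n/2}-J^{\otimes n/2}\big\|\le(1+2\epsilon')^{n/2}-1\le2n\epsilon'.
\end{equation}
Since $J^{\otimes n/2}F=F\circ\pi$ for every $F$, \eqref{EQ:trunc} yields
\begin{equation}
\big\|\sigma\circ\pi-\Phi^{\otimes n/2}\tilde g_\sigma\big\|_1\le\epsilon+3e^{-d}+10n\epsilon'.
\end{equation}
Finally, a monomial of $\tilde g_\sigma$ contains fewer than $d/(4G)$ full pairs and at most $d$ other variables. Its image under $\Phi^{\otimes n/2}$ thus has degree at most
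\begin{equation}
\frac d{4G}(N+2)+d\Big(\frac N{8G}+1\Big)\le\frac{d(N+2)}{2G}=\frac\delta G\cdot\frac{n(N+2)}2,
\end{equation}
where the inequality uses $N\ge8G$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{LEM:split}]
For $z>0$, let $f(z)$ be the natural logarithm of the least $n$ for which an $(n,e^{-z},e^{-z})$-splitting exists. The function $f$ is nondecreasing, and it is finite by Lemma \ref{LEM:exist}. For $3\le G\le\sqrt z$, set
\begin{equation}
F(z,G)=f(22G+2)+22G+2+\ln(4z)+\Big\lceil\frac z{\ln G}\Big\rceil\big(f(\ln(48G))+4\ln z\big).\label{EQ:F}
\end{equation}
We claim that, for all $z$ above an absolute constant,
\begin{equation}
F(z,G)\le z^2\quad\Longrightarrow\quad f(z)\le F(z,G).\label{EQ:chain}
\end{equation}

Apply Lemma \ref{LEM:amp} to a shortest splitting with parameter $e^{-22G-2}$, taking $k=2\lceil ze^{22G+2}\rceil$. The result is an $(n_0,\delta_0,e^{-2z})$-splitting with $\delta_0=e^{-22G}$, $n_0$ even, $\delta_0n_0\ge2z$, and
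\begin{equation}
\ln n_0\le f(22G+2)+22G+2+\ln(4z).
\end{equation}
Apply the same lemma to a shortest splitting with parameter $\frac1{48G}$, taking $k=2\lceil24Gz^3\rceil\le z^4$. The result is an $(N,\frac1{8G},e^{-z^3})$-splitting with $N$ even, $N\ge8G$, and
\begin{equation}
\ln N\le f(\ln(48G))+4\ln z.
\end{equation}

Starting from the first of these splittings, apply Lemma \ref{LEM:comp} a total of $\lceil z/\ln G\rceil\le z+1$ times, always with the second one as the inner splitting. Each step divides the relative degree by $G$ and multiplies the dimension by the integer $(N+2)/2\in[G,N]$. Consequently, all dimensions are even and at most $e^{F(z,G)}\le e^{z^2}$, and the product of the dimension and the relative degree never falls below $2z$. The error at every stage is at most
\begin{equation}
e^{-2z}+(z+1)\big(3e^{-2z}+10e^{z^2-z^3}\big)\le e^{-z}.
\end{equation}
The hypotheses of Lemma \ref{LEM:comp} therefore hold at each step. The final relative degree is at most $e^{-z}$, which proves \eqref{EQ:chain}.

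We use \eqref{EQ:chain} twice. With $G=3$, it gives $f(z)=O(z\ln z)$ for $z\ge2$. Now take $G=\sqrt z$ and put $y=\ln(48\sqrt z)$, so that $2\le y\le\ln z$ for large $z$. The first bound gives $f(22G+2)=O(z)$ and $f(y)/y=O(\ln y)$. Moreover,
\begin{equation}
\Big\lceil\frac z{\ln G}\Big\rceil=\frac zy\Big(1+O\Big(\frac1{\ln z}\Big)\Big).
\end{equation}
Hence $F(z,\sqrt z)\le zf(y)/y+O(z)$, which is at most $z^2$ for large $z$. By \eqref{EQ:chain}, there is an absolute $z_0$ such that
\begin{equation}
\frac{f(z)}z\le\frac{f(y)}y+O(1),\qquad z\ge z_0.
\end{equation}
After at most $\log^*z$ iterations the argument falls below $z_0$, and $f(z)/z$ is bounded on $[\ln2,z_0]$. Setting $z=\ln(1/\delta)$, we conclude that $f(z)=O\big(\ln(1/\delta)\log^*(1/\delta)\big)$.
\end{IEEEproof}

\section{Hiding a Single Symbol}\label{SEC:symbol}

One bit is hidden from all but the full set of coordinates by encoding it as a parity. With zero error, even three messages cannot be hidden from much more than three quarters of the coordinates (see Proposition \ref{PROP:zero} below). The parity-splitting lemma hides a large alphabet from nearly all of them, at the price of a small error.

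\begin{proposition}[Inner Code]\label{PROP:inner}
For every $\delta\in(0,\frac16]$ there are a power of two $K\in[64\delta^{-2},128\delta^{-2}]$, an integer $N\le\delta^{-O(\log^*(1/\delta))}$, probability mass functions (PMFs) $P_s$ on $\Omega_N$ indexed by $K$ symbols $s$, and a decoder $\varphi$ on $\Omega_N$, such that:
\begin{enumerate}
\item the marginal of $P_s$ on any set of fewer than $(1-\delta)N$ coordinates does not depend on $s$;
\item $P_s(\varphi\ne s)\le\delta/64$ for every $s$.
\end{enumerate}
\end{proposition}

\begin{IEEEproof}
Choose $K=2^r$ in the stated range and put $\xi=\delta/(256rK)$. Since $\xi\ge\delta^{14}$, Lemma \ref{LEM:split} provides an $(N,\xi,\xi)$-splitting $(\sigma,\tau)$ with $N$ as stated.

Draw independent uniform $\mathbf C_1,\dots,\mathbf C_r\in\Omega_N$. Define $\sigma_i(\mathbf x)=\sigma(\mathbf C_i\mathbf x)$ and $\varphi=(\sigma_1,\dots,\sigma_r)$. For a nonempty $\mathcal T\subseteq[1:r]$ with least element $i$, let $\sigma_{\mathcal T}=\prod_{j\in\mathcal T}\sigma_j$. The identity $\sigma=\chi\tau$ gives
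\begin{equation}
\sigma_{\mathcal T}(\mathbf x)=\chi(\mathbf x)\,\chi(\mathbf C_i)\,\tau(\mathbf C_i\mathbf x)\prod_{j\in\mathcal T\setminus\{i\}}\sigma(\mathbf C_j\mathbf x).
\end{equation}
Let $\psi_{\mathcal T}$ be the right-hand side with $\tau$ and $\sigma$ replaced by $g_\tau$ and $g_\sigma$. Then $\psi_{\mathcal T}$ is $\chi$ times a polynomial of degree at most $r\xi N\le\delta N$. By \eqref{EQ:orth}, it is orthogonal to every function of fewer than $(1-\delta)N$ coordinates, and in particular $\E\psi_{\mathcal T}=0$.

For each fixed $\mathbf x$, \eqref{EQ:prod} shows that the expectation of $|\sigma_{\mathcal T}(\mathbf x)-\psi_{\mathcal T}(\mathbf x)|$ over the centers is at most $2r\xi$. We may therefore fix the centers so that
\begin{equation}
\Delta\triangleq\sum_{\mathcal T\ne\emptyset}|\sigma_{\mathcal T}-\psi_{\mathcal T}|\quad\text{satisfies}\quad\|\Delta\|_1\le2rK\xi=\frac\delta{128}.
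\end{equation}
For $s\in\{-1,1\}^r$, write $s_{\mathcal T}=\prod_{j\in\mathcal T}s_j$ and set
\begin{equation}
h_s=1+\sum_{\mathcal T\ne\emptyset}s_{\mathcal T}\psi_{\mathcal T},\qquad P_s=2^{-N}\,\frac{h_s+\Delta}{1+\|\Delta\|_1}.\label{EQ:Ps}
\end{equation}
Since $1+\sum_{\mathcal T\ne\emptyset}s_{\mathcal T}\sigma_{\mathcal T}=K\one_{\{\varphi=s\}}$, we have the pointwise bound
\begin{equation}
\big|h_s-K\one_{\{\varphi=s\}}\big|\le\Delta.\label{EQ:pointwise}
\end{equation}
Thus $P_s\ge0$, and its total mass is one because $\E h_s=1$. The dependence of $P_s$ on $s$ is only through the functions $\psi_{\mathcal T}$, which proves the first property. On the set $\{\varphi\ne s\}$, \eqref{EQ:pointwise} gives $h_s+\Delta\le2\Delta$. Hence $P_s(\varphi\ne s)\le2\|\Delta\|_1\le\delta/64$.
\end{IEEEproof}

\begin{remark}
The term $\Delta$ in \eqref{EQ:Ps} is common to all symbols. It restores nonnegativity without leaking anything. Its mass is small, which is all that the decoder needs, but its $L^2$ norm is not controlled.
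\end{remark}

\section{Wiretap Channel II}\label{SEC:wtc}

\subsection{Problem Definition}

We use the model of \cite{GCP}. The main channel is a DMC $Q_{Y|X}$ with finite alphabets $\mathcal X$ and $\mathcal Y$, where $|\mathcal X|\ge2$. The eavesdropper knows the code, selects $\mathcal S\subseteq[1:n]$ with $|\mathcal S|\le\alpha n$, and observes the channel inputs $\mathbf X^{\mathcal S}=(X_i)_{i\in\mathcal S}$.

\begin{definition}[Code]
An $(n,R)$ code consists of a message set $\mathcal M$ with $|\mathcal M|\ge2^{nR}$, a PMF $f_m$ on $\mathcal X^n$ for each $m\in\mathcal M$, and a decoder $\phi:\mathcal Y^n\to\mathcal M$. To send $m$, the encoder draws $\mathbf X\sim f_m$. The maximal error probability is $\max_m\mathbb P(\phi(\mathbf Y)\ne m\,|\,m\text{ is sent})$.
\end{definition}

\begin{definition}[Perfect Secrecy]
A code is $\alpha$-perfectly-secret if, for every $\mathcal S$ with $|\mathcal S|\le\alpha n$, the marginal of $f_m$ on $\mathcal S$ does not depend on $m$.
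\end{definition}

Equivalently, $I(M;\mathbf X^{\mathcal S})=0$ for all such $\mathcal S$ and all message distributions. In other words, the SS metric of \cite{GCP} is exactly zero.

\begin{definition}[Perfect-Secrecy Capacity]
The perfect-secrecy capacity $\CP(\alpha)$ is the supremum of the rates $R$ for which there are $\alpha$-perfectly-secret $(n,R)$ codes, for all large $n$, whose maximal error probability tends to zero.
\end{definition}

The function $\CP$ is nonincreasing. We measure the noise of the main channel by its \emph{overlap}
\begin{equation}
\omega=\min_{x,x'\in\mathcal X}\sum_{y\in\mathcal Y}\min\big\{Q_{Y|X}(y|x),Q_{Y|X}(y|x')\big\}.
\end{equation}
It vanishes exactly when two inputs cannot be confused, that is, when the zero-error capacity of the channel is positive.

\subsection{Results}

We first recall the barrier for codes that never err. A short proof is included in Appendix \ref{APP:zero}.

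\begin{proposition}[Zero-Error Barrier \cite{Friedman,DSS}]\label{PROP:zero}
Consider an $\alpha$-perfectly-secret code with zero error probability over the noiseless binary channel. If $\alpha\ge\frac12$ and $t=\lfloor\alpha n\rfloor$, then
\begin{equation}
|\mathcal M|\le1+\frac n{2t+2-n}\le n+1.
\end{equation}
\end{proposition}

A vanishing error probability changes the answer.

\begin{theorem}[General Main Channel]\label{TM:general}
There is an absolute constant $B$ such that, with
\begin{equation}
\rho(\alpha)=(1-\alpha)^{B\log^*\frac1{1-\alpha}},
\end{equation}
the following holds for every $\alpha\in[\frac12,1)$ and every main channel.
\begin{enumerate}
\item If $\omega\le\rho(\alpha)$, then $\CP(\alpha)\ge\rho(\alpha)$. This rate is achieved with two input letters and an error probability that is exponentially small in $n$.
\item If $\omega\ge1-\alpha$, then $\CP(\alpha)=0$.
\end{enumerate}
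In particular, $\CP(\alpha)>0$ for all $\alpha<1$ if and only if the main channel has positive zero-error capacity.
\end{theorem}

\begin{theorem}[Noiseless Binary Main Channel]\label{TM:binary}
For the noiseless binary main channel and every $\alpha\in[\frac12,1)$,
\begin{equation}
(1-\alpha)^{B\log^*\frac1{1-\alpha}}\le\CP(\alpha)\le1-h\Big(\frac\alpha2\Big)\le(1-\alpha)^2.\label{EQ:binary}
\end{equation}
\end{theorem}

The SS-capacity of this channel is $1-\alpha$. Perfect secrecy therefore has the same critical fraction as SS, but a capacity of strictly smaller order as $\alpha\to1$.

\begin{corollary}[Adaptive and Quantum Eavesdroppers]\label{COR:quantum}
For the binary codes of Theorem \ref{TM:binary}, the output of an algorithm that makes at most $\alpha n$ adaptive classical queries to the codeword, or at most $\alpha n/2$ quantum queries, is independent of the message.
\end{corollary}

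\begin{IEEEproof}
The probability of each output is a polynomial of degree at most $\alpha n$ in the codeword. This is immediate for decision trees and is the theorem of Beals \emph{et al.} \cite{BBCMW} for quantum algorithms. By perfect secrecy, every monomial of that degree has the same expectation under all messages.
\end{IEEEproof}

\begin{remark}
The range of quantum query fractions in Corollary \ref{COR:quantum}, namely every constant below $\frac12$, cannot be enlarged. Indeed, $n/2+O(\sqrt n)$ quantum queries recover the entire codeword with high probability \cite{vanDam}.
\end{remark}

\begin{remark}[Secret Sharing]
Give each bit of the codeword to a different party. Theorem \ref{TM:binary} then shares a secret of $\Omega_\alpha(n)$ bits among $n$ parties, with one-bit shares and perfect privacy against any $\alpha n$ of them. Reconstruction from all the shares fails with exponentially small probability.
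\end{remark}

\subsection{Proofs}

\subsubsection{Theorem \ref{TM:general} - Direct Part}

Put $\delta=(1-\alpha)/3$, and take $K$, $N$, $P_s$ and $\varphi$ from Proposition \ref{PROP:inner}. Identify the $K$ symbols with the field $\mathbb F_K$. Since $\delta\ge(1-\alpha)^3$, the bound on $N$ allows an absolute choice of $B$ for which
\begin{equation}
\rho(\alpha)\le\frac\delta{64N}.\label{EQ:B}
\end{equation}
Label by $\pm1$ two inputs that attain the minimum in the definition of $\omega$. The maximum-likelihood decision between them errs with probability at most $\omega$ under either input. The inner code is now concatenated with a standard pair of nested linear codes, as in \cite{CCGHV}.

\textbf{Outer Code:} Let
\begin{equation}
k=\lfloor n/N\rfloor,\quad t=\lfloor(1-\delta)k\rfloor,\quad k_2=\lceil(1-\tfrac\delta2)k\rceil,\quad k_1=\lfloor(1-\tfrac\delta4)k\rfloor.
\end{equation}
For large $k$, there is a $k_1\times k$ matrix $\mathsf G$ over $\mathbb F_K$ with two properties:
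\begin{enumerate}
\item[(i)] every $t$ columns of the submatrix formed by the first $k_2$ rows are linearly independent;
\item[(ii)] $\mathbf v\mathsf G$ has Hamming weight greater than $\delta k/8$ for every $\mathbf v\ne\mathbf 0$.
\end{enumerate}
To see this, draw $\mathsf G$ uniformly and recall that $K\ge64/\delta^2$. By the union bound, (i) fails with probability at most
\begin{equation}
\binom ktK^{t-k_2}\le2^{o(k)}\Big(\frac e\delta\Big)^{\delta k}K^{-\delta k/2}\le2^{o(k)}\Big(\frac e8\Big)^{\delta k}.
\end{equation}
The number of words of weight at most $\delta k/8$ is at most $(8eK/\delta)^{\delta k/8}$. Hence (ii) fails with probability at most
\begin{equation}
K^{k_1-k}\Big(\frac{8eK}\delta\Big)^{\delta k/8}\le\Big(\frac{8e}{\delta K}\Big)^{\delta k/8}.
\end{equation}
Both bounds tend to zero.

\textbf{Encoder:} The message set is $\mathbb F_K^{k_1-k_2}$. To send $\mathbf m$, draw $\mathbf U$ uniformly from $\mathbb F_K^{k_2}$ and form $(S_1,\dots,S_k)=(\mathbf U,\mathbf m)\mathsf G$. Given this word, draw the $i$-th block of $N$ channel inputs from $P_{S_i}$, independently over $i$. The remaining $n-kN$ inputs are fixed. The rate tends to $\delta\log_2K/(4N)$, which exceeds $\rho(\alpha)$ by \eqref{EQ:B}.

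\textbf{Decoder:} Make a binary decision on each channel output and apply $\varphi$ to each block. Then decode to the nearest word in the row space of $\mathsf G$ and read off its message.

\textbf{Error Probability Analysis:} Condition on $(S_1,\dots,S_k)$. The blocks are decoded independently. By Proposition \ref{PROP:inner} and \eqref{EQ:B}, each is decoded incorrectly with probability at most
\begin{equation}
\frac\delta{64}+N\omega\le\frac\delta{32}.
\end{equation}
Property (ii) guarantees that any $\delta k/16$ incorrect symbols are corrected. By Hoeffding's inequality, the error probability is at most $\exp(-\delta^2k/512)$ for every message.

\textbf{Security Analysis:} Fix $\mathcal S$ with $|\mathcal S|\le\alpha n$. Let $\mathcal E$ be the set of blocks in which $\mathcal S$ has at least $(1-\delta)N$ positions. For large $k$,
\begin{equation}
|\mathcal E|\le\frac{(1-3\delta)(k+1)N}{(1-\delta)N}\le(1-2\delta)(k+1)\le t.
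\end{equation}
Given $(S_1,\dots,S_k)$, the law of $\mathbf X^{\mathcal S}$ is a product over the blocks. By Proposition \ref{PROP:inner}, the factor of a block outside $\mathcal E$ does not depend on its symbol. The law of $\mathbf X^{\mathcal S}$ given the message is therefore determined by the law of $(S_i)_{i\in\mathcal E}$ given the message. By property (i), the latter is uniform for every message. The code is thus $\alpha$-perfectly-secret.

\subsubsection{Theorem \ref{TM:general} - Converse}

Perfectly secret codes are semantically secure. By \cite[Theorem 2]{GCP}, the SS-capacity of the WTC II is
\begin{equation}
\max_{Q_{U,X}:\ U-X-Y}\big[I(U;Y)-\alpha I(U;X)\big],\label{EQ:GCP}
\end{equation}
so this expression bounds $\CP(\alpha)$ from above. The largest total variation distance between two rows of $Q_{Y|X}$ is $1-\omega$. By \cite{Cohen}, the channel contracts every relative entropy by at least this factor, and so $I(U;Y)\le(1-\omega)I(U;X)$. Consequently, \eqref{EQ:GCP} is zero when $\omega\ge1-\alpha$.

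For the last assertion of the theorem, apply the direct part and the monotonicity of $\CP$ if $\omega=0$. If $\omega>0$, apply the converse with $\alpha=\max\{\frac12,1-\omega\}$.

\subsubsection{Theorem \ref{TM:binary}}

The lower bound is Theorem \ref{TM:general} with $\omega=0$. For the upper bound, let $T=\lfloor\alpha n/2\rfloor$ and $V=\sum_{j\le T}\binom nj$, and define
\begin{equation}
\Lambda(\mathbf x)=\frac1{V^2}\Big(\sum_{|\mathcal S|\le T}\chi_{\mathcal S}(\mathbf x)\Big)^2.
\end{equation}
This polynomial is nonnegative, has degree at most $\alpha n$, equals $1$ at the all-ones word, and has mean $1/V$.

Consider an $\alpha$-perfectly-secret code with maximal error probability $\epsilon$, and put
\begin{equation}
q_m(\mathbf x)=\sum_{\mathbf y:\ \phi(\mathbf y)=m}\Lambda(\mathbf{xy}).
\end{equation}
Then $q_m\ge\one_{\{\phi=m\}}$, and $\sum_mq_m$ is the constant $2^n/V$. For any fixed message $m_0$,
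\begin{equation}
(1-\epsilon)|\mathcal M|\le\sum_m\E_{f_m}q_m\stackrel{(a)}=\sum_m\E_{f_{m_0}}q_m=\frac{2^n}V,
\end{equation}
where (a) follows from perfect secrecy and $\deg q_m\le\alpha n$. As $V=2^{nh(\alpha/2)+o(n)}$, we obtain $\CP(\alpha)\le1-h(\alpha/2)$. The last inequality in \eqref{EQ:binary} follows from the standard bound $h(x)\ge4x(1-x)$.

\section{Summary and Concluding Remarks}\label{SEC:summary}

We showed that the binary WTC II admits perfect secrecy at a positive rate for every tapped fraction below one. The limit of one half for linear codes, resilient functions and perfect all-or-nothing transforms comes from requiring error-free decoding, and zero leakage alone does not impose it. Among noisy main channels, those that support all tapped fractions are exactly the ones with positive zero-error capacity.

The exact value of $\CP(\alpha)$ is not determined here. The constant $B$ was not estimated, and the rates we obtain are very small. For small $\alpha$ we do not improve on the Gilbert--Varshamov rate. The factor $\log^*$ enters because the inner splitting in Lemma \ref{LEM:comp} must be accurate enough to be used in every block at once. We do not know whether it can be removed, which would make the decay of the capacity exactly polynomial in $1-\alpha$.

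\appendices

\section{Existence of the Polynomial in \eqref{EQ:H}}\label{APP:H}

This is a classical case of Bernstein's weighted approximation problem. Let $\kappa=0.1\lambda$. Consider the Banach space of functions $F:\mathbb Z\to\mathbb R$ with $F(j)e^{-\kappa|j|}\to0$ as $|j|\to\infty$, normed by $\sup_j|F(j)|e^{-\kappa|j|}$. Its continuous linear functionals are given by the sequences $\mu$ with $\sum_j|\mu(j)|e^{\kappa|j|}<\infty$.

Suppose that $\mu$ annihilates all polynomials. The function $\sum_j\mu(j)e^{\mathrm ij\zeta}$ is holomorphic in the strip $|\operatorname{Im}\zeta|<\kappa$, and all its derivatives vanish at $\zeta=0$. It is therefore identically zero, and so is $\mu$. By the Hahn--Banach theorem, the polynomials are dense.

Choose a polynomial $H_1$ within distance $\epsilon/2$ of the indicator of $\{0\}$. Since $\epsilon\le1$, we have $H_1(0)\ge\frac12$, and $H=H_1/H_1(0)$ satisfies \eqref{EQ:H}.

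\section{Proof of Proposition \ref{PROP:zero}}\label{APP:zero}

Let $K=|\mathcal M|$ and $\gamma=2t+2-n\ge1$. By perfect secrecy, the functions $F_m=2^nf_m$ share the same component $F_{\mathrm{low}}\ne0$ in degrees at most $t$. Write $F_m=F_{\mathrm{low}}+H_m$.

The adjacency operator $\mathsf A$ of the cube multiplies $\chi_{\mathcal S}$ by $n-2|\mathcal S|$. Because $F_m\ge0$,
\begin{equation}
0\le\E[F_m\mathsf AF_m]\le n\|F_{\mathrm{low}}\|_2^2-\gamma\|H_m\|_2^2.
\end{equation}
Zero error means that the $F_m$ have disjoint supports, so $\E[H_mH_{m'}]=-\|F_{\mathrm{low}}\|_2^2$ for $m\ne m'$. It follows that
\begin{equation}
0\le\Big\|\sum_mH_m\Big\|_2^2\le\Big(\frac{Kn}\gamma-K(K-1)\Big)\|F_{\mathrm{low}}\|_2^2,
\end{equation}
and hence $K\le1+n/\gamma$.

\end{document}
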